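\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mypar}[1]{\medskip\noindent{\sffamily\bfseries #1.}~}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bz}{\mathbf{z}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\row}{row}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{A Tight Lower Bound for Biclique Detection:\\ The Role of Overlapping Reachable Sets}
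\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Deciding whether an $n$-vertex graph contains the complete bipartite graph $K_{k,k}$ is one of the basic pattern detection problems. Exhaustive search takes $n^{k+O(1)}$ time. For cliques, the Exponential Time Hypothesis (ETH) has long been known to force an exponent linear in $k$. For bicliques, Lin proved a lower bound of $n^{\Omega(\sqrt{k})}$ under the randomized ETH, and a linear exponent was later derived from an average-case conjecture on planted cliques. Does the worst-case hardness of satisfiability already force a linear exponent?

We prove that it does. Assuming the randomized ETH, detecting $K_{k,k}$ requires $n^{\Omega(k)}$ time. For every $\eps>0$, the bound holds even for distinguishing bipartite graphs that contain $K_{k,k}$ from those in which any $k$ vertices on each side span fewer than $\eps k^2$ edges. It therefore extends to every constant factor approximation of the balanced biclique and densest subgraph problems, and to the detection of every dense bipartite pattern.
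\end{abstract}

\section{Introduction}

Finding a small pattern in a large input graph is a central task in graph algorithms. For a pattern on $O(k)$ vertices and an input on $n$ vertices, exhaustive search takes $n^{O(k)}$ time, and one wants to know when a much smaller exponent is possible. For the $k$-clique it is not: an $f(k)\,n^{o(k)}$ algorithm would refute the Exponential Time Hypothesis~\cite{CHKX06}.

We study the bipartite analogue. In the $k$-\textsc{Biclique} problem, we are given a graph $G$ and must decide whether it has a subgraph isomorphic to $K_{k,k}$. Lower bounds here have been much harder to obtain. Even $W[1]$-hardness was a prominent open problem until the work of Lin~\cite{Lin18}. His reduction squares the parameter. It gives a lower bound of $n^{\Omega(\sqrt k)}$ under the randomized ETH, and it leaves the right exponent open. Manurangsi, Rubinstein, and Schramm~\cite{MRS21} obtained $n^{\Omega(k)}$ by introducing a new average-case assumption, the Strongish Planted Clique Hypothesis. To our knowledge, no linear exponent has been derived from the ETH, or even from the stronger Gap-ETH. This brings us to the following question.

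\medskip
\emph{Does the exponential hardness of 3-SAT imply that $k$-\textsc{Biclique} requires $n^{\Omega(k)}$ time?}
\medskip

We answer it affirmatively, under the hypothesis used by Lin. The hard instances also have an arbitrarily large constant gap in density.

\begin{theorem}\label{thm:main}
Assume the randomized ETH. For every $\eps\in(0,1)$ there is a constant $c>0$ such that the following holds for all sufficiently large $k$. No randomized algorithm with running time $O(n^{ck})$ can distinguish between these two kinds of $n$-vertex bipartite graphs.

\textsc{Yes}: some $k$ left vertices have at least $\max(k,n^{1-\eps})$ common neighbors.

\textsc{No}: every set of at most $k$ left vertices and at most $k$ right vertices spans fewer than $\eps k^2$ edges.

In particular, $k$-\textsc{Biclique} has no $f(k)\,n^{o(k)}$ time algorithm, for any function $f$.
\end{theorem}

The gap yields tight exponents for several related problems.

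\begin{corollary}\label{cor:main}
Assume the randomized ETH, and fix constants $g>1$ and $\eps\in(0,1)$. Each of the following tasks requires $n^{\Omega(k)}$ time.
\begin{enumerate}[label=(\arabic*)]
\item Finding $K_{t,t}$ with $t\geq k/g$ in a graph that contains $K_{k,k}$.
\item Approximating, within a factor $g$, the maximum number of edges spanned by $2k$ vertices.
\item Detecting $H$ as a (not necessarily induced) subgraph, where $H$ is any bipartite graph with $k$ vertices and at least $\eps k^2$ edges.
\end{enumerate}
\end{corollary}

The ETH is due to Impagliazzo and Paturi~\cite{IP01}. Our reduction uses random choices, so we need the usual version for randomized algorithms.

\begin{conjecture}[Randomized ETH]
There is a constant $\delta>0$ such that no randomized algorithm with error probability at most $1/3$ decides 3-SAT on $v$ variables in time $O(2^{\delta v})$.
\end{conjecture}

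\subsection{Main Ideas}

\mypar{Background: Partitioned Matches}
Our argument has parallels in the work of Bera, Pashanasangi, and Seshadhri~\cite{BPS21} on homomorphism counting in bounded degeneracy graphs. Their lower bound encodes a hard instance in a sparse incidence structure whose vertices are split into classes. The solutions become the \emph{partitioned} matches of the pattern, those that use one vertex of each class. All other matches are cancelled by inclusion-exclusion. Their upper bound studies how the sets reachable from the sources of a DAG overlap. Either the overlaps reveal a global obstruction, or some source overlaps the others so simply that it can be peeled off.

Partitioned bicliques are easily seen to be as hard to find as cliques, so inclusion-exclusion gives an $n^{\Omega(k)}$ bound for \emph{counting} bicliques. A detection algorithm cannot subtract, and the unwanted matches must be absent altogether. We use a partitioned incidence structure that resembles that of~\cite{BPS21}, and we eliminate the unwanted matches by a peeling argument on reachable sets. In our setting, the global obstruction to peeling is a satisfying assignment.

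\mypar{From Reachable Sets to Bicliques}
Given a formula of size $N$, we build a DAG of depth one with $2^{O(N/k)}$ sources, split into $k$ classes. Each source reaches $s$ sinks. If the formula is satisfiable, then some $k$ sources, one per class, reach only $ks/r$ sinks in total, where $r$ is a large constant. If it is unsatisfiable, then any $t\leq k$ sources reach at least $ts/2$ sinks. To get a bipartite graph, we put the sources on the left and random sets of sinks on the right. A source is joined to the sets that contain everything it reaches. Sources that reach few sinks then have many common neighbors. This last step is a form of Lin's threshold construction~\cite{Lin18}. Lin starts from an additive gap of one in the size of a union. A multiplicative gap lets us keep both sides of the biclique at size $k$.

\mypar{Sources Are Slices of a Tensor}
We write a witness for the formula as a symmetric $r$-linear map on a vector space $V$, using $O(N)$ bits. Class $a$ is given a subspace $U_a$ of relative dimension $O(1/k)$. A source of that class is a guess for the restriction of the map to $U_a\times V^{r-1}$, and it reaches its further restrictions to products of $r$ of the subspaces. The $k$ slices of a single map reach each of their sinks $r$ times. Conversely, heavy overlap between different classes yields many slices of a single map, by a transitivity argument in the style of Raz and Safra~\cite{RS97}. Algebraic geometry codes ensure that any such collection of slices certifies the whole formula.

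\mypar{Sources of the Same Class}
The main difficulty is that many sources may come from one class. These say nothing about the formula, so they must overlap very little. We choose the $U_a$ so that a random restriction loses only a $\lambda$ fraction of the dimension of any small space of slices, where $\lambda$ is a small constant. This does not suffice, because a set with much additive structure can shrink drastically under a map with a small kernel. We therefore color the sources at random, so that color classes have no small subsets of very low rank, and we guess the colors of the $k$ correct slices. Excluding sets of rank at most $\gamma$ times their size costs $2^{O(\gamma N/\lambda)}$ guesses. So we can afford it only if $\gamma$ is much smaller than $\lambda$. Our main technical lemma shows that $\gamma=O(\lambda^2)$ is enough.

\section{Related Work}

Lin~\cite{Lin18} proved the $W[1]$-hardness of $k$-\textsc{Biclique} and the $n^{\Omega(\sqrt k)}$ bound. Under Gap-ETH, Chalermsook et al.~\cite{CCK17} extended that bound to constant factor approximation. They also ruled out fixed-parameter $o(k)$-approximations. For constant factor approximation of the densest $k$-subgraph, their technique gives $n^{\Omega(\log k)}$ (see the discussion in~\cite{MRS21}). Bukh, Karthik, and Narayanan~\cite{BKN21} proved tight bounds for choosing one set from each of $k$ collections so as to maximize the intersection. The intersections in their instances are much larger than $k$, so this does not give a linear exponent for balanced bicliques.

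The statements closest to ours are those of Manurangsi, Rubinstein, and Schramm~\cite{MRS21}. They obtain the bounds of Corollary~\ref{cor:main} by assuming that detecting a planted clique takes $n^{\Omega(\log n)}$ time. From that assumption they also handle dense patterns that are not bipartite, and they get larger inapproximability factors. We do not recover these two results.

Much more is known for partitioned copies, where the input comes with a vertex coloring~\cite{Marx10,CDNW25}. Dalirrooyfard, Vuong, and Vassilevska Williams~\cite{DVW19} and Dalirrooyfard and Vassilevska Williams~\cite{DW22} give lower bounds for uncolored detection in terms of the clique number, chromatic number, or core of the pattern. All three are trivial for a bipartite pattern.

Guruswami, Lin, Ren, Sun, and Wu~\cite{GLRSW24} derived a constant gap for parameterized constraint satisfaction from the ETH. Bafna, Karthik, and Minzer~\cite{BKM25} obtained a nearly linear exponent for that problem. These results concern assignments with one value per variable, which is the partitioned setting. We borrow from~\cite{GLRSW24} the use of vector-valued encodings over a fixed field. The use of algebraic geometry codes to keep a proof at linear length follows Ben-Sasson et al.~\cite{BKKMS16}.

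Our subspaces form a subspace design in the sense of Guruswami and Xing~\cite{GX13}. Our color classes are subspace-evasive sets, which Guruswami~\cite{Gur11} used to shorten lists in list decoding. Bounding the overlap within a class is a list recovery question, and list recovery of subspace design codes is studied by Brakensiek, Chen, Dhar, and Zhang~\cite{BCDZ25}. We need the loss to be a small constant for sets of size up to $k$, at a rate independent of $k$, and we prove this directly.

\section{Preliminaries}

We write $[k]=\{1,\ldots,k\}$, and logarithms are to base two. For a set $B$ of vectors, $\rk(B)$ is the dimension of its span. In a DAG, $R(u)$ is the set of sinks reachable from a source $u$, and $R(A)=\bigcup_{u\in A}R(u)$. A DAG has \emph{depth one} if every edge goes from a source to a sink.

A CNF formula is \emph{sparse} if each clause has between one and three literals and each variable occurs at most three times. Its \emph{size} $N$ is the number of occurrences of variables. The next fact follows from the sparsification lemma~\cite{IPZ01}, after replacing the occurrences of each variable by copies joined in a cycle of implications.

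\begin{fact}\label{fact:sparse}
Assuming the randomized ETH, there is a constant $\delta_0>0$ such that no randomized algorithm decides the satisfiability of sparse formulas in time $O(2^{\delta_0N})$.
\end{fact}

In the proofs, $k$ is fixed and $N$ tends to infinity. Thus $O(\cdot)$ may hide a factor that depends on $k$, but the named constants $c$, $C$, and $C_1$ do not depend on $k$. Finite objects that do not depend on the formula are built into the reduction.

\mypar{Algebraic geometry codes}
We need a substitute for low degree polynomials over a field whose size does not grow with $k$.

\begin{theorem}[Garcia and Stichtenoth~\cite{GS96}]\label{thm:gs}
Let $p$ be a prime power and $\ell=p^j$ with $j\geq1$. There is a function field over $\F_{p^2}$ with genus at most $\ell$ and at least $(p-1)\ell$ rational places.
\end{theorem}

\begin{lemma}\label{lem:ag}
Let $p\geq16$ be a prime power and $\ell=p^j$ with $j\geq1$. There are a set $\Omega$ of $(p-2)\ell$ points and linear spaces $L\subseteq L'$ of functions $\Omega\to\F_{p^2}$ with the following properties.
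\begin{enumerate}[label=(\arabic*)]
\item $L$ contains the constants, and every product of four members of $L$ lies in $L'$.
\item Any values at any $\ell$ points of $\Omega$ are attained by some member of $L$.
\item A nonzero member of $L'$ has at most $12\ell$ zeros, and $\dim L'\leq12\ell+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a rational place $P_\infty$ of the function field in Theorem~\ref{thm:gs}, and let $\Omega$ consist of $(p-2)\ell$ other rational places. Let $L$ and $L'$ be the Riemann--Roch spaces of $3\ell P_\infty$ and $12\ell P_\infty$, evaluated on $\Omega$. Properties (1) and (3) follow from the bounds on the pole order. Subtracting $\ell$ rational places from $3\ell P_\infty$ leaves a divisor of degree $2\ell$, which is at least twice the genus. By the Riemann--Roch theorem the dimension drops by exactly $\ell$, which gives (2).
\end{proof}

\section{Reachable Sets and Satisfiability}\label{sec:dag}

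In this section, we translate satisfiability into a gap in the size of reachable sets.

\begin{theorem}\label{thm:dag}
For every integer $r\geq3$ and every $\delta>0$, there is a constant $C$ such that the following holds for all sufficiently large $k$. Let $s=\binom{k-1}{r-1}$. Given a sparse formula $\varphi$ of size $N$, a randomized algorithm constructs in time $O(2^{CN/k})$
\begin{itemize}
\item a DAG of depth one whose sources have outdegree $s$,
\item a partition of its set $\cS$ of sources into classes $\cS_1,\ldots,\cS_k$, and
\item a coloring $h:\cS\to[J]$, where $J^k=O(2^{\delta N})$.
\end{itemize}
For $\chi\in[J]^k$, let $\cS(\chi)=\bigcup_{a\in[k]}\{u\in\cS_a:h(u)=\chi_a\}$. With probability $1-o(1)$, the following properties hold.
\begin{enumerate}[label=(\Roman*)]
\item If $\varphi$ is satisfiable, then there are $\chi$ and $A\subseteq\cS(\chi)$ with $|A|=k$ and $|R(A)|=ks/r$.
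\item If $\varphi$ is unsatisfiable, then $|R(A)|\geq s|A|/2$ for every $\chi$ and every $A\subseteq\cS(\chi)$ with $|A|\leq k$.
\end{enumerate}
\end{theorem}

\mypar{Outline of the Proof}
Section~\ref{sec:lemma} contains the linear algebra that controls overlaps within a class. It makes no reference to formulas. In Section~\ref{sec:encode}, we encode $\varphi$ by tests that each read a thin slice of a multilinear map. In Section~\ref{sec:construct}, the slices that pass these tests become the sources of the DAG, and we verify property (I). In Section~\ref{sec:unsat}, we bound the overlaps between classes and deduce property (II).

\subsection{Main Technical Lemma}\label{sec:lemma}

Suppose a random linear map nearly preserves the dimension of every small subspace. We show that it also nearly preserves the size of a small set, unless that set has a subset of very low rank.

\begin{lemma}\label{lem:lossless}
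Let $0<\lambda\leq2^{-14}$ be such that $1/(2\lambda)$ is an integer. Let $\pi$ be a random linear map on a finite vector space $E$. Assume that
\begin{equation}\label{eq:kernel}
\EE[\dim(W\cap\ker\pi)]\leq\lambda\dim W
\end{equation}
for every subspace $W\subseteq E$ of dimension at most $k$. Let $A\subseteq E$ have size at most $k$, and assume that $\rk(B)>600\lambda^2|B|$ for every $B\subseteq A$ with $|B|\geq2$. Then $\EE[|\pi(A)|]\geq\frac34|A|$.
\end{lemma}

\begin{proof}
For $\theta\in(0,1]$, call a nonempty set $B\subseteq A$ \emph{$\theta$-crowded} if every $x\in B$ satisfies
\[
\Pr[\pi(x)\in\pi(B\setminus\{x\})]\geq\theta.
\]
When two elements of $B$ collide, the span of $B$ meets $\ker\pi$ nontrivially. Hence \eqref{eq:kernel} gives
\begin{equation}\label{eq:crowded}
|B|\geq\rk(B)\geq\theta/\lambda\qquad\text{for every $\theta$-crowded $B$.}
\end{equation}
The following claim bounds the rank from the other side.

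\begin{claim}\label{clm:merge}
Suppose every $(\theta/2)$-crowded set has size at least $\Lambda>0$. Then every $\theta$-crowded set $B$ satisfies $\rk(B)\leq2|B|\,(1/\Lambda+e^{-\theta/(8\lambda)})$.
\end{claim}

\begin{proof}
Let $t=1/(2\lambda)$, and draw independent copies $\pi_1,\ldots,\pi_t$ of $\pi$. After step $j$, consider the graph on $B$ in which two elements are adjacent if they collide under one of $\pi_1,\ldots,\pi_j$. Let $c_j$ be its number of components, so $c_0=|B|$.

Condition on the first $j$ maps. At least $c_j-|B|/\Lambda$ components have size less than $\Lambda$. Such a component $D$ is not $(\theta/2)$-crowded. So it contains an element $x$ that collides with $D\setminus\{x\}$ under $\pi_{j+1}$ with probability less than $\theta/2$. Since $B$ is $\theta$-crowded, $x$ collides with $B\setminus D$ with probability at least $\theta/2$, and then $D$ merges with another component. The number of components drops by at least half the number of components that take part in a merge. Therefore
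\[
\EE[c_{j+1}\mid\pi_1,\ldots,\pi_j]\leq c_j-\tfrac{\theta}{4}\,(c_j-|B|/\Lambda).
\]
By induction, $\EE[c_t]\leq|B|/\Lambda+(1-\theta/4)^t|B|\leq|B|\,(1/\Lambda+e^{-\theta/(8\lambda)})$.

Let $W$ be the span of $B$. It is spanned by one element from each final component, together with the spaces $W\cap\ker\pi_j$ for $j\in[t]$. Taking expectations and using \eqref{eq:kernel},
\[
\dim W\leq\EE[c_t]+t\lambda\dim W=\EE[c_t]+\tfrac12\dim W.
\]
The claim follows.
\end{proof}

We apply the claim twice. Note that $e^{-1/(64\lambda)}\leq\lambda$, because $\lambda\leq2^{-14}$. By \eqref{eq:crowded}, every $\frac1{16}$-crowded set has size at least $1/(16\lambda)$. So every $\frac18$-crowded set $B$ satisfies
\[
1/(8\lambda)\leq\rk(B)\leq2|B|\,(16\lambda+\lambda),
\]
and has size at least $1/(272\lambda^2)$. So every $\frac14$-crowded set $B$ satisfies
\[
\rk(B)\leq2|B|\,(272\lambda^2+\lambda^2)\leq600\lambda^2|B|.
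\]
A crowded set has at least two elements, so the assumption on $A$ excludes $\frac14$-crowded sets.

Thus every nonempty $B\subseteq A$ has an element $x$ that collides with $B\setminus\{x\}$ with probability less than $1/4$. For this element, $\EE[|\pi(B)|]\geq\EE[|\pi(B\setminus\{x\})|]+3/4$. Peeling off the elements of $A$ one at a time proves the lemma.
\end{proof}

\subsection{Encoding the Formula}\label{sec:encode}

\mypar{Parameters}
We choose the parameters in the following order. Only the last two depend on $k$.
\begin{enumerate}[label=(\arabic*)]
\item Let $p$ be a power of two with $p\geq2400r+3$. Set $q=p^2$, $\F=\F_q$, and $C_1=5460\,r^{r+1}p\log q$.
\item Choose $\lambda>0$ such that $1/(2\lambda)$ is an integer, $\lambda\leq2^{-14}r^{-2}$, and $2400\lambda C_1\leq\delta$. Set $\rho=\lambda/(2r)$.
\item Let $\ell$ be the largest power of $p$ with $14r\ell\leq\rho k$, and set $\sigma=k^3$.
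\end{enumerate}
We take $k$ large enough that $\ell\geq p$ and $k\geq200r$. The maximality of $\ell$ gives
\begin{equation}\label{eq:ell}
\ell>\frac{\lambda k}{28r^2p}.
\end{equation}
Let $Y$ be a vector space over $\F$ of the least dimension for which
\[
M:=\sigma^2(13\ell\sigma)^{r-2}\dim Y\geq2N/\ell^2.
\]
For large $N$, we have $M\leq3N/\ell^2$.

\mypar{A Grid of Equations}
Assign to each variable of $\varphi$ a random row in $[\ell]$, and to each clause a random column in $[\ell]$, all independently. Place each occurrence of a variable in the cell given by the row of the variable and the column of the clause. The number of occurrences in a cell has mean $N/\ell^2$. Its variance is $O(N)$, since each occurrence shares a variable or a clause with at most four others. By Chebyshev's inequality, with probability $1-o(1)$ every cell receives at most $M$ occurrences. We assume this from now on. (Otherwise the algorithm outputs an empty DAG.)

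Consider a matrix $X=(X_{ij})_{i,j\in[13\ell]}$ with entries in $\F^M$. For $i\in[13\ell]$, write
\[
\row_i(X)=(X_{i1},\ldots,X_{i\ell}),\qquad\col_i(X)=(X_{1i},\ldots,X_{\ell i}).
\]
Both are vectors in $\F^{\ell M}$. Give each occurrence $o$ in cell $(i,j)$ its own coordinate $x_o$ of $X_{ij}$. For each occurrence $o$, write the equation $x_o-x_{o'}=0$, where $o'$ is the first occurrence of the same variable. For each clause, write the equation $\prod_o(x_o-b_o)=0$. Here $o$ ranges over the occurrences in the clause, and $b_o\in\{0,1\}$ is the value that makes the literal true.

A satisfying assignment solves these equations. Conversely, a solution gives a satisfying assignment once all values outside $\{0,1\}$ are replaced by $0$. Each equation of the first kind lies within a row, and each equation of the second kind lies within a column. Collecting them, and padding with zero polynomials, we obtain maps $f_i,g_i:\F^{\ell M}\to\F^{\ell M}$ of degree at most three with the following property. The formula is satisfiable if and only if some $X$ satisfies
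\begin{equation}\label{eq:grid}
f_i(\row_i(X))=0\quad\text{and}\quad g_i(\col_i(X))=0\qquad\text{for all }i\in[\ell].
\end{equation}

\mypar{Row and Column Tests}
An unsatisfiable formula might violate only one equation in \eqref{eq:grid}. We use the remaining entries of $X$ to make a violation visible almost everywhere. Take $\Omega$, $L$, and $L'$ from Lemma~\ref{lem:ag}, and fix distinct points $P_1,\ldots,P_\ell\in\Omega$. Choose $\psi_1,\ldots,\psi_\ell\in L$ such that $\psi_i(P_j)$ is $1$ if $i=j$ and $0$ otherwise. The members of $L'$ that vanish at $P_1,\ldots,P_\ell$ form a space of dimension at most $11\ell+1\leq12\ell$. Let $\psi_{\ell+1},\ldots,\psi_{13\ell}$ span this space. Finally, let $Q_1,\ldots,Q_k$ run cyclically through the other $(p-3)\ell$ points of $\Omega$.

For $a\in[k]$, we say that $X$ passes \emph{row test $a$} if the following holds at $Q=Q_a$:
\begin{equation}\label{eq:test}
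\sum_{i\leq\ell}\psi_i(Q)\,f_i\Big(\sum_{j\leq\ell}\psi_j(Q)\row_j(X)\Big)=\sum_{j>\ell}\psi_j(Q)\row_j(X).
\end{equation}
\emph{Column test $a$} is the same, with $g_i$ and $\col_j$ in place of $f_i$ and $\row_j$.

\begin{lemma}\label{lem:tests}
If $\varphi$ is satisfiable, then some $X$ passes all tests. If some $X$ passes more than $k/(100r)$ row tests and more than $k/(100r)$ column tests, then $\varphi$ is satisfiable.
\end{lemma}

\begin{proof}
Regard both sides of \eqref{eq:test} as functions of $Q\in\Omega$. All their coordinates lie in $L'$. At $Q=P_i$, the left side equals $f_i(\row_i(X))$ and the right side is zero.

Suppose $\varphi$ is satisfiable. Choose the entries $X_{ij}$ with $i,j\leq\ell$ to satisfy \eqref{eq:grid}. The left side of \eqref{eq:test} then vanishes at every $P_i$. So we can choose $\row_j(X)$ for $j>\ell$ to make \eqref{eq:test} an identity. We choose $\col_j(X)$ for $j>\ell$ in the same way. The two choices involve disjoint entries of $X$.

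Now suppose $\varphi$ is unsatisfiable, and take any $X$. Some equation in \eqref{eq:grid} fails, say $f_i(\row_i(X))\neq0$; the case of a column is symmetric. Then some coordinate of the difference of the two sides of \eqref{eq:test} is a nonzero member of $L'$. It has at most $12\ell$ zeros, so the number of row tests passed is at most
\[
12\ell\left\lceil\frac{k}{(p-3)\ell}\right\rceil\leq\frac{12k}{p-3}+12\ell\leq\frac{k}{200r}+\rho k\leq\frac{k}{100r}.\qedhere
\]
\end{proof}

\mypar{Matrices as Multilinear Maps}
Let $V_1,\ldots,V_r$ be copies of $\F^{13\ell}\otimes\F^\sigma$, and let $e_1,\ldots,e_{13\ell}$ be the standard basis of $\F^{13\ell}$. We use $\bz$ to abbreviate the trailing arguments of a multilinear map. A multilinear map $Z:V_1\times\cdots\times V_r\to Y$ determines a matrix whose $(i,j)$ entry is the map
\[
(y,y',\bz)\mapsto Z(e_i\otimes y,\,e_j\otimes y',\,\bz)\qquad\text{on }\F^\sigma\times\F^\sigma\times V_3\times\cdots\times V_r.
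\]
These entries lie in a space of dimension $M$, which we identify with $\F^M$. This gives a linear bijection between the maps $Z$ and the matrices $X$, so we may apply the tests to $Z$.

Let $T_a\subseteq\F^{13\ell}$ be the span of $\sum_{j\leq\ell}\psi_j(Q_a)e_j$ and $\sum_{j>\ell}\psi_j(Q_a)e_j$. Let $T_a^1\subseteq V_1$ and $T_a^2\subseteq V_2$ be the copies of $T_a\otimes\F^\sigma$. Each has dimension at most $2\sigma$. Equation \eqref{eq:test} reads only two linear combinations of the rows of $X$. Hence row test $a$ depends only on the restriction of $Z$ to $T_a^1\times V_2\times\cdots\times V_r$. Likewise, column test $a$ depends only on the restriction to $V_1\times T_a^2\times V_3\times\cdots\times V_r$.

\subsection{The DAG and the Satisfiable Case}\label{sec:construct}

Let $V=V_1\oplus\cdots\oplus V_r$, a space of dimension $13r\ell\sigma$. We first enlarge the test spaces to a subspace design.

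\begin{lemma}\label{lem:design}
There are subspaces $U_1,\ldots,U_k\subseteq V$ with $T_a^1\oplus T_a^2\subseteq U_a$ and $\dim U_a\leq5\sigma$ such that the following holds. For every finite-dimensional space $Y'$, and every space $W$ of linear maps $V\to Y'$ with $\dim W\leq k$,
\[
\sum_{a\in[k]}\dim\{f\in W:f\text{ vanishes on }U_a\}\leq\rho k\dim W.
\]
In particular, a nonzero linear map on $V$ vanishes on $U_a$ for at most $\rho k$ indices $a$, and any more than $\rho k$ of the subspaces together span $V$.
\end{lemma}

\begin{proof}
Let $U_a$ be spanned by $T_a^1$, $T_a^2$, and $\sigma$ independent uniformly random vectors of $V$. First let $Y'=\F$. For $1\leq d\leq k$, there are at most $q^{13r\ell\sigma d}$ spaces $W$ of dimension $d$. For each of them there are at most $q^{k^3}$ sequences of subspaces $W_1,\ldots,W_k\subseteq W$. If $\sum_a\dim W_a\geq14r\ell d$, then the probability that $W_a$ vanishes on $U_a$ for all $a$ is at most $q^{-14r\ell\sigma d}$. The union bound over all these events is at most $k\,q^{k^3-r\ell\sigma}<1$. Fix subspaces for which none of them occurs. Since $14r\ell\leq\rho k$, the inequality holds for $Y'=\F$.

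For general $Y'$, write each $f\in W$ in coordinates as $(f^1,f^2,\ldots)$, and let
\[
W^{(j)}=\{f^j:f\in W,\ f^1=\cdots=f^{j-1}=0\}.
\]
Then $\dim W=\sum_j\dim W^{(j)}$. Apply the same identity to the subspace of $W$ that vanishes on $U_a$. It shows that this subspace has dimension at most $\sum_j\dim\{f\in W^{(j)}:f\text{ vanishes on }U_a\}$. Now sum over $a$ and use the first case for each $W^{(j)}$.
\end{proof}

We will restrict several arguments at once.

\begin{lemma}\label{lem:restrict}
Let $W$ be a space of multilinear maps with $\dim W\leq k$. Select $j\leq r$ arguments that range over $V$. Draw $b_1,\ldots,b_j$ uniformly without replacement from a subset of $[k]$ of size at least $k-2$, and restrict the $i$th selected argument to $U_{b_i}$. The kernel of this restriction on $W$ has expected dimension at most $\lambda\dim W$.
\end{lemma}

\begin{proof}
Restrict one argument at a time. At each step, regard the current image of $W$ as a space of linear maps in the next argument. Given the earlier indices, the next index is uniform on at least $k/2$ values. By Lemma~\ref{lem:design}, the expected loss of dimension in this step is at most $2\rho\dim W$. The total is at most $2r\rho\dim W=\lambda\dim W$.
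\end{proof}

\begin{definition}[Slices and sources]
A \emph{slice} of class $a$ is a multilinear map $u:U_a\times V^{r-1}\to Y$ that is symmetric in its last $r-1$ arguments. The slices of class $a$ form a vector space $E_a$. A slice $u\in E_a$ is a \emph{source} if
\begin{enumerate}[label=(\arabic*)]
\item the map $(x,y,\bz)\mapsto u(x,y,\bz)$ on $T_a^1\times V_2\times V_3\times\cdots\times V_r$ passes row test $a$, and
\item the map $(x,y,\bz)\mapsto u(y,x,\bz)$ on $V_1\times T_a^2\times V_3\times\cdots\times V_r$ passes column test $a$.
\end{enumerate}
The sources of class $a$ form the set $\cS_a$. Slices of different classes are always regarded as distinct.
\end{definition}

\begin{definition}[Sinks]
Let $u\in E_a$, and let $I\subseteq[k]$ be an $r$-element set that contains $a$. Define $u|_I:\prod_{b\in I}U_b\to Y$ by
\[
u|_I\big((x_b)_{b\in I}\big)=u\big(x_a,(x_b)_{b\in I\setminus\{a\}}\big).
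\]
The order of the last $r-1$ arguments does not matter, by symmetry. In the DAG, a source $u\in\cS_a$ has an edge to the sink $(I,u|_I)$ for each such $I$.
\end{definition}

Each source has outdegree $s=\binom{k-1}{r-1}$. To bound the number of sources, note that
\[
\dim E_a\leq5\sigma(13r\ell\sigma)^{r-1}\dim Y=65\,r^{r-1}\ell M\leq195\,r^{r-1}N/\ell.
\]
By \eqref{eq:ell}, we get $|E_a|\leq n_0$, where $n_0:=2^{C_1N/(\lambda k)}$. Let $J$ be the least power of two with $J\geq n_0^{2400\lambda^2}$. Give each source $u$ an independent uniformly random color $h(u)\in[J]$. By the choice of $\lambda$,
\[
J^k\leq2^k\cdot2^{2400\lambda C_1N}=O(2^{\delta N}).
\]
The construction spends time polynomial in $N$ on each slice. So it runs in time $O(2^{CN/k})$ for $C=2C_1/\lambda$.

\begin{lemma}\label{lem:sat}
If $\varphi$ is satisfiable, then there are $\chi$ and $A\subseteq\cS(\chi)$ with $|A|=k$ and $|R(A)|=ks/r$.
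\end{lemma}

\begin{proof}
By Lemma~\ref{lem:tests}, some $Z:V_1\times\cdots\times V_r\to Y$ passes all tests. Let $\pr_i:V\to V_i$ be the projections, and define $\widetilde Z:V^r\to Y$ by
\[
\widetilde Z(x_1,\ldots,x_r)=\sum_\omega Z\big(\pr_1x_{\omega(1)},\ldots,\pr_rx_{\omega(r)}\big),
\]
where $\omega$ ranges over the permutations of $[r]$. This map is symmetric. On $V_1\times\cdots\times V_r$ only the identity contributes, so there it equals $Z$. Hence the restriction $u_a$ of $\widetilde Z$ to $U_a\times V^{r-1}$ is a source. Let $A=\{u_1,\ldots,u_k\}$ and $\chi_a=h(u_a)$. For each $r$-element set $I$, the maps $u_a|_I$ with $a\in I$ all coincide. Therefore $|R(A)|=\binom kr=ks/r$.
\end{proof}

\subsection{The Unsatisfiable Case}\label{sec:unsat}

We begin with the overlaps within a class. This step does not depend on satisfiability.

\begin{lemma}\label{lem:within}
With probability $1-o(1)$, every set $A$ of at most $k$ sources with the same class and the same color satisfies $|R(A)|\geq\frac34s|A|$.
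\end{lemma}

\begin{proof}
Fix a class $a$ and an integer $t$ with $2\leq t\leq k$. A $t$-element subset of $E_a$ of rank at most $600\lambda^2t$ is specified by $\lfloor600\lambda^2t\rfloor\leq k$ vectors and at most $k^2$ coefficients. So there are at most $q^{k^2}n_0^{600\lambda^2t}$ such sets. A given set of $t$ sources is monochromatic with probability $J^{1-t}\leq J^{-t/2}\leq n_0^{-1200\lambda^2t}$. We take a union bound over these sets, and over $a$ and $t$. With probability $1-o(1)$, every monochromatic $B\subseteq\cS_a$ with $2\leq|B|\leq k$ has $\rk(B)>600\lambda^2|B|$.

Assume this event, and let $A\subseteq\cS_a$ be as in the statement. Choose a uniformly random $r$-element set $I$ that contains $a$, and let $\pi(u)=u|_I$. By Lemma~\ref{lem:restrict}, this random linear map on $E_a$ satisfies \eqref{eq:kernel}. Lemma~\ref{lem:lossless} gives $|R(A)|=s\,\EE[|\pi(A)|]\geq\frac34s|A|$.
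\end{proof}

Overlaps between classes are governed by the following graph.

\begin{definition}[Agreement graph]
Sources $u\in\cS_a$ and $v\in\cS_b$ \emph{agree} if $a\neq b$ and $u(x,y,\bz)=v(y,x,\bz)$ for all $x\in U_a$, $y\in U_b$, and $\bz\in V^{r-2}$. The \emph{agreement graph} has vertex set $\cS$, and its edges are the pairs that agree.
\end{definition}

\begin{lemma}\label{lem:disagree}
Let $u\in\cS_a$ and $v\in\cS_b$ be distinct sources that do not agree.
\begin{enumerate}[label=(\arabic*)]
\item The sources that agree with both $u$ and $v$ lie in at most $\rho k$ classes.
\item If $a\neq b$, then $|R(u)\cap R(v)|\leq\lambda\binom{k-2}{r-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
First suppose $a=b$, and let $w\in\cS_d$ agree with both. For $x\in U_a$ and $y\in U_d$, we have $u(x,y,\bz)=w(y,x,\bz)=v(x,y,\bz)$. So $u-v$, regarded as a nonzero linear map in its second argument, vanishes on $U_d$. By Lemma~\ref{lem:design}, this holds for at most $\rho k$ classes $d$.

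Now suppose $a\neq b$. The map $f(x,y,\bz)=u(x,y,\bz)-v(y,x,\bz)$ on $U_a\times U_b\times V^{r-2}$ is nonzero. Let $w\in\cS_d$ agree with both, and take $x\in U_a$, $y\in U_b$, and $z\in U_d$. Suppressing the last $r-3$ arguments, and using symmetry and agreement in turn,
\[
u(x,y,z)=u(x,z,y)=w(z,x,y)=w(z,y,x)=v(y,z,x)=v(y,x,z).
\]
So $f$, regarded as a linear map in its third argument, vanishes on $U_d$. Again there are at most $\rho k$ such classes. This proves (1).

For (2), a common sink of $u$ and $v$ comes from a set $I\supseteq\{a,b\}$ with $u|_I=v|_I$. This equality says that $f$ vanishes when its last $r-2$ arguments are restricted to the spaces indexed by $I\setminus\{a,b\}$. Apply Lemma~\ref{lem:restrict} to the span of $f$. It shows that this happens for at most a $\lambda$ fraction of the $\binom{k-2}{r-2}$ sets $I$.
\end{proof}

A large clique in the agreement graph is the global obstruction mentioned in the introduction.

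\begin{lemma}\label{lem:clique}
If the agreement graph has a clique of size at least $k/(32r)$, then $\varphi$ is satisfiable.
\end{lemma}

\begin{proof}
The members of the clique have distinct classes. Write $u_a$ for the member of class $a$. Since $k\geq200r$, we can split these classes into disjoint sets $K_1$ and $K_2$, each of size more than $k/(100r)\geq\rho k$. By Lemma~\ref{lem:design}, the spaces indexed by $K_1$ span $V$, and so do those indexed by $K_2$.

Choose linear maps $x\mapsto x_a\in U_a$, for $a\in K_1$, such that $x=\sum_{a\in K_1}x_a$ for all $x\in V$. Define a multilinear map $Z:V^r\to Y$ by
\[
Z(x,y,\bz)=\sum_{a\in K_1}u_a(x_a,y,\bz).
\]
For $b\in K_2$, $y\in U_b$, and $x\in V$, agreement gives
\begin{equation}\label{eq:glue}
Z(x,y,\bz)=\sum_{a\in K_1}u_b(y,x_a,\bz)=u_b(y,x,\bz).
\end{equation}
If also $x\in U_a$ for some $a\in K_1$, then the right side equals $u_a(x,y,\bz)$. The spaces $U_b$ with $b\in K_2$ span $V$. So $Z(x,y,\bz)=u_a(x,y,\bz)$ for all $x\in U_a$ and all $y\in V$.

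Now restrict $Z$ to $V_1\times\cdots\times V_r$. By the last identity, it passes row test $a$ for every $a\in K_1$. By \eqref{eq:glue}, it passes column test $b$ for every $b\in K_2$. Lemma~\ref{lem:tests} shows that $\varphi$ is satisfiable.
\end{proof}

Without this obstruction, there is always a source that we can peel off.

\begin{lemma}\label{lem:peel}
Suppose $\varphi$ is unsatisfiable, and let $A$ be a nonempty set of at most $k$ sources. Then there is a source $u\in A$ such that the members of $A$ agreeing with $u$ lie in fewer than $k/(8r)$ classes.
\end{lemma}

\begin{proof}
Suppose not. Call a class \emph{heavy} if it contains more than $16r$ members of $A$. There are fewer than $k/(16r)$ heavy classes. Let $\Gamma$ be the agreement graph on the members of $A$ outside the heavy classes. Every member of $A$ agrees with at least $k/(16r)$ vertices of $\Gamma$. Thus $\Gamma$ is nonempty and has minimum degree at least $k/(16r)$. By Lemma~\ref{lem:disagree}(1), two distinct nonadjacent vertices of $\Gamma$ have at most $16r\cdot\rho k=8\lambda k$ common neighbors in $\Gamma$.

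Count the triples $(u,v,w)$ in $\Gamma$ where $u$ and $v$ are distinct nonadjacent neighbors of $w$. There are at most $|V(\Gamma)|^2\cdot8\lambda k$ of them. So some vertex has a neighborhood $D$ with at most $8\lambda k^2$ ordered pairs of distinct nonadjacent vertices. Since $|D|\geq k/(16r)$ and $\lambda\leq2^{-14}r^{-2}$, this number is at most $|D|^2/8$.

Delete from $D$ every vertex that is nonadjacent to at least $|D|/4$ other vertices of $D$. At least $|D|/2\geq k/(32r)$ vertices remain. If two of them were nonadjacent, they would have at least $|D|/2>8\lambda k$ common neighbors, which is impossible. So the remaining vertices form a clique, contradicting Lemma~\ref{lem:clique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dag}]
The running time and the bound on $J$ were established in Section~\ref{sec:construct}, and property (I) is Lemma~\ref{lem:sat}. For property (II), let $\varphi$ be unsatisfiable and assume the event of Lemma~\ref{lem:within}. Let $A\subseteq\cS(\chi)$ have size $t\leq k$. Each set $A_a=A\cap\cS_a$ is monochromatic, so
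\begin{equation}\label{eq:classes}
\sum_{a\in[k]}|R(A_a)|\geq\tfrac34st.
\end{equation}

Apply Lemma~\ref{lem:peel} repeatedly, each time placing the source it provides last among those that remain. This orders $A$ as $u_1,\ldots,u_t$, so that the earlier sources agreeing with $u_i$ lie in fewer than $k/(8r)$ classes. Let $d_i$ be the number of sinks in $R(u_i)$ that are also reached by an earlier source of another class.

Two given classes lie together in $\binom{k-2}{r-2}\leq sr/k$ of the sets $I$. So the sources of any one other class reach at most $sr/k$ sinks of $R(u_i)$ in total. An earlier source of another class that does not agree with $u_i$ reaches at most $\lambda sr/k$ of them, by Lemma~\ref{lem:disagree}(2). Hence
\[
d_i\leq\frac{k}{8r}\cdot\frac{sr}{k}+k\cdot\frac{\lambda sr}{k}\leq\frac s4.
\]

Suppose a sink is reached by members of $A$ from exactly $j\geq1$ classes. It is counted $j$ times on the left side of \eqref{eq:classes}. Consider the first source that reaches it in each of these classes. All but one of them are preceded by such a source of another class, so the sink contributes at least $j-1$ to $\sum_id_i$. Therefore
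\[
|R(A)|\geq\sum_{a\in[k]}|R(A_a)|-\sum_{i\in[t]}d_i\geq\tfrac34st-\tfrac14st=\tfrac12st.\qedhere
\]
\end{proof}

\section{Reachable Sets and the Biclique Lower Bound}

We now turn the DAG of Theorem~\ref{thm:dag} into bipartite graphs and prove Theorem~\ref{thm:main}.

\mypar{Outline of the Proof}
We build one random bipartite graph $G$ whose left side consists of all the sources. Each color vector $\chi$ selects a subgraph $G_\chi$. If the formula is satisfiable, then some $G_\chi$ is a \textsc{Yes} instance. Otherwise, all of them are \textsc{No} instances. The graphs $G_\chi$ share their random choices, so the analysis needs no union bound over $\chi$.

\mypar{Construction of the Graphs}
Fix $\eps\in(0,1)$, and let $\delta_0$ be the constant of Fact~\ref{fact:sparse}. Apply Theorem~\ref{thm:dag} with $r=\lceil16/\eps^2\rceil$ and $\delta=\delta_0/3$, and condition on properties (I) and (II). Let $n_1=|\cS|+N$, so that $n_1$ tends to infinity and $n_1=O(2^{CN/k})$. Let $\tau$ be the least positive integer such that
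\[
\nu:=2^{\tau sk\eps/8}\geq n_1^{4/\eps}.
\]
By minimality, $\nu=O(n_1^{4/\eps})$.

The left side of $G$ is $\cS$, and the right side has $\lceil\nu\rceil$ vertices. Each right vertex $w$ receives a set $D_w$ of sinks, which includes every sink with probability $2^{-\tau}$. All these choices are independent. We join $u\in\cS$ to $w$ if $R(u)\subseteq D_w$. For any $A\subseteq\cS$, the events that the various right vertices are adjacent to all of $A$ are independent, and
\begin{equation}\label{eq:common}
\Pr[w\text{ is adjacent to all of }A]=2^{-\tau|R(A)|}.
\end{equation}
The graph $G_\chi$ is obtained from $G$ by deleting the edges at left vertices outside $\cS(\chi)$. All these graphs have the same number $n$ of vertices, and $\nu\leq n\leq3\nu$.

\begin{lemma}\label{lem:yes}
If $\varphi$ is satisfiable, then with probability $1-o(1)$ some $G_\chi$ is a \textsc{Yes} instance.
\end{lemma}

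\begin{proof}
Take $\chi$ and $A$ from property (I). The probability in \eqref{eq:common} is $2^{-\tau ks/r}=\nu^{-8/(\eps r)}\geq\nu^{-\eps/2}$. So the number of common neighbors of $A$ is binomial with mean at least $\nu^{1-\eps/2}$. By Chebyshev's inequality, it is at least half its mean with probability $1-o(1)$. For large $N$, this exceeds $\max(k,n^{1-\eps})$.
\end{proof}

\begin{lemma}\label{lem:no}
If $\varphi$ is unsatisfiable, then with probability $1-o(1)$ every $G_\chi$ is a \textsc{No} instance.
\end{lemma}

\begin{proof}
Let $t=\lceil\eps k/2\rceil$. Fix a set $A$ of at most $k$ sources that is contained in some $\cS(\chi)$. Call a right vertex \emph{rich} for $A$ if it has at least $t$ neighbors in $A$ in the graph $G$. By property (II), any $t$ members of $A$ reach at least $st/2$ sinks. By \eqref{eq:common}, a given right vertex is rich with probability at most $2^k\cdot2^{-\tau st/2}\leq2^k\nu^{-2}$. Hence the probability that at least $t$ right vertices are rich for $A$ is at most
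\[
\big(\lceil\nu\rceil\cdot2^k\nu^{-2}\big)^t=O(\nu^{-\eps k/2})=O(n_1^{-2k}).
\]
There are at most $n_1^k$ choices of $A$. So with probability $1-o(1)$, each of them has fewer than $t$ rich vertices.

Assume this event, and take at most $k$ vertices on each side of some $G_\chi$. Let $A$ consist of the chosen left vertices that lie in $\cS(\chi)$; the other left vertices are isolated. The chosen right vertices that are rich for $A$ contribute at most $(t-1)k$ edges. The remaining ones contribute at most $k(t-1)$ edges. The total is less than $\eps k^2$.
\end{proof}

\subsection{Proof of Main Theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $c=\delta\eps/(4C)$, which does not depend on $k$. Suppose that, for some sufficiently large $k$, a randomized algorithm distinguishes \textsc{Yes} from \textsc{No} instances in time $O(n^{ck})$. By stopping it after this many steps, we may assume that the time bound holds on every input.

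Given a sparse formula $\varphi$, construct the DAG and the graph $G$. For each $\chi\in[J]^k$, run the algorithm $O(N)$ times on $G_\chi$ and take the majority answer. With enough repetitions, the error probability on a \textsc{Yes} or \textsc{No} instance is $o(J^{-k})$. Accept $\varphi$ if some majority answer is \textsc{Yes}. By Theorem~\ref{thm:dag} and Lemmas~\ref{lem:yes} and~\ref{lem:no}, the outcome is correct with probability $1-o(1)$.

We have $n=O(2^{4CN/(\eps k)})$, and so $n^{ck}=O(2^{\delta N})$. The DAG is built in time $O(2^{CN/k})$. The graph $G$ and each $G_\chi$ are built in time polynomial in $n$, with a degree that does not depend on $k$. For large $k$, each of these times is also $O(2^{\delta N})$. Since $J^k=O(2^{\delta N})$, the total running time is $O(N\cdot2^{2\delta N})=O(2^{\delta_0N})$. This contradicts Fact~\ref{fact:sparse}.

Finally, a \textsc{Yes} instance contains $K_{k,k}$ and a \textsc{No} instance does not. An $f(k)\,n^{o(k)}$ algorithm for $k$-\textsc{Biclique} would distinguish them in time $O(n^{ck})$ for every large fixed $k$.
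\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1), apply Theorem~\ref{thm:main} with $1/g^2$ in place of $\eps$. A \textsc{No} instance contains no $K_{t,t}$ with $t=\lceil k/g\rceil$.

For (2), apply it with $1/(2g)$ in place of $\eps$. A \textsc{Yes} instance has $2k$ vertices that span $k^2$ edges. Any $2k$ vertices of a \textsc{No} instance include at most $k$ on one side, and those on the other side split into two sets of size at most $k$. So they span fewer than $k^2/g$ edges.

For (3), apply it with the given $\eps$. A \textsc{Yes} instance contains $K_{k,k}$ and hence $H$. In a \textsc{No} instance, no $k$ vertices span as many edges as $H$ has.
\end{proof}

\section{Conclusion}

We have shown that, under the randomized ETH, the best exponent for $k$-\textsc{Biclique} is $\Theta(k)$. The same holds for its constant factor approximation and for the detection of dense bipartite patterns. We mention two questions that remain.

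Our reduction uses randomness to color the sources and to choose the right vertices. We do not know how to remove it, so the linear exponent is still open under the deterministic ETH. The reduction also relies on the sparsity of the formula, and it does not give a reduction from $k$-clique to $O(k)$-\textsc{Biclique}.

Our graphs are bipartite, so they say nothing about patterns with odd cycles. Under the randomized ETH, does it take $n^{\Omega(k)}$ time to distinguish graphs with a $k$-clique from graphs in which every $k$ vertices span fewer than $\eps k^2$ edges? A positive answer would extend Corollary~\ref{cor:main}(3) to all dense patterns.

\end{document}
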